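\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\begin{document}

\title{A composite function theorem with linear loss of differentiability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{58C25, 32B20, 26E10, 13J07}
\keywords{Composite functions, loss of differentiability, Nash subanalytic
sets, Gevrey classes, Eisenstein power series.}

\begin{abstract}
Let $\vp:M\to\R^n$ be a proper real analytic mapping whose image is Nash
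subanalytic, for instance any proper polynomial mapping. Over each compact set
there are an integer $\lambda$ and one linear operator $f\mapsto F$ that solves
$f=F\circ\vp$ and carries, for every $r\ge1$, the formal composites of class
$\cC^r$ continuously into $\cC^{[r/\lambda]}(\R^n)$. A formal composite of Gevrey
order $1+\sigma$ has a solution of order $1+\lambda\sigma$. For algebraic data the
result in class $\cC^r$ is global and extends to systems $f=A\cdot(F\circ\vp)$.
Among compact subanalytic sets of pure dimension, the Gevrey composite function
property characterizes the Nash sets. A counterexample shows that without the
Nash hypothesis the loss may grow arbitrarily fast, even when the theorem holds
in class $\cC^\infty$. The proof rests on a residue formula, which inverts the
composition of power series with estimates that are uniform in the point and in
the order.
\end{abstract}
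\maketitle

\section{Introduction}

An even function of class $\cC^r$ is a function of class $\cC^{[r/2]}$ of $x^2$
(\cite{Wh}). Barban\c con extended this to symmetric functions (\cite{Ba1}) and
then to all finite reflection groups (\cite{Ba2}): an invariant of class $\cC^r$
is a function of class $\cC^{[r/h]}$ of the basic invariants, $h$ being their
highest degree. A loss by a constant factor is also known for finite groups
(\cite{BR}) and for compact groups (\cite{Ru}). We show that this behavior has
nothing to do with groups.

Let $\vp:M\to\R^n$ be a proper real analytic mapping. A function $f\in\cC^r(M)$
is a \emph{formal composite} if for every $b\in\vp(M)$ there is a polynomial $P$
such that $f-P\circ\vp$ is $r$-flat on $\vp^{-1}(b)$. These functions form a
closed subspace $\cC^r_\vp(M)$ of $\cC^r(M)$, and we put
$\cC^\infty_\vp=\bigcap_r\cC^r_\vp$. When $\vp$ is given by the basic invariants
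of a compact group, $\cC^r_\vp$ is the space of invariant functions. The
composite function problem is to write a formal composite as $F\circ\vp$, with
$F$ as regular as possible.

In class $\cC^\infty$ it was solved by Glaeser for generic submersions
(\cite{Gl}), by Tougeron in the algebraic case (\cite{To2}), and by Bierstone and
Milman whenever the image is Nash subanalytic (\cite{BM1}; see \cite{BS} for
continuous linear solutions). This last hypothesis, recalled in section 2,
includes the other two. In finite class, Bierstone, Milman and Paw\l ucki proved
that over a compact set, for every $m$, there is some $r(m)$ such that formal
composites of class $\cC^{r(m)}$ have solutions of class $\cC^m$ (\cite{BMP}).
Their theorem says nothing about the growth of $r(m)$.

The formal counterpart of $r(m)$ is the Chevalley function, which compares the
orders of vanishing of $F$ and $F\circ\vp$. Building on Izumi's theorem
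(\cite{Iz1}), Adamus, Bierstone and Milman bounded it linearly and uniformly for
Nash images (\cite{ABM}). However, as Bierstone, Campesato and Milman point out in
\cite[\S6]{BCM}, inserting this bound in the method of \cite{BMP} does not
directly give a linear $r(m)$. The method also uses a {\L}ojasiewicz exponent,
attached to minors and to a stratification that change with $m$. They sketch a
proof of linearity for the division problem $f=A\cdot F$, in which $\vp$ is the
identity.

In ultradifferentiable classes, composite function theorems are known for generic
submersions (\cite{CC}, \cite{BBC}) and for invariants of finite groups and polar
representations (\cite{Ra}). We know of none for a general singular image.

Our main result gives a linear loss for every Nash image, with an operator that
does not depend on the class.

\begin{thm}\label{thm1}
Let $\vp:M\to\R^n$ be a proper real analytic mapping with Nash subanalytic image,
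and let $K\subset\R^n$ be compact. There is an integer $\lambda\ge1$ with the
following properties.
\begin{enumerate}
\item There is a linear mapping $T:\cC^1_\vp(M)\to\cC^0(\R^n)$ such that
$f=(Tf)\circ\vp$ on $\vp^{-1}(K)$, and which for every $r=1,2,\ldots,\infty$
restricts to a continuous mapping
\[T:\cC^r_\vp(M)\longrightarrow\cC^{[r/\lambda]}(\R^n).\]
\item If $f\in\cC^\infty_\vp(M)$ is Gevrey of order $1+\sigma$, $\sigma>0$, then
$f=F\circ\vp$ on $\vp^{-1}(K)$ for a function $F$ that is Gevrey of order
$1+\lambda\sigma$ on $\R^n$.
\end{enumerate}
\end{thm}

For algebraic data one integer serves on the whole space, and we can treat the
systems considered in \cite{BCM}. A Nash manifold or mapping is one that is
analytic and semialgebraic.

\begin{thm}\label{thm2}
Let $M\subset\R^N$ be a Nash manifold, $\vp:M\to\R^n$ a proper Nash mapping, and
$A$ a $p\times q$ matrix of Nash functions on $M$. Let $\cC^r_{\vp,A}$ be the space
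of $f\in\cC^r(M)^p$ such that, for each $b$, $f-A\cdot(P\circ\vp)$ is $r$-flat on
$\vp^{-1}(b)$ for some vector of polynomials $P$. There are an integer $\lambda$
and a linear mapping $T$ on $\cC^\lambda_{\vp,A}$ such that $f=A\cdot(Tf\circ\vp)$
on $M$, and $T$ is continuous from $\cC^r_{\vp,A}$ to $\cC^{[r/\lambda]}(\R^n)^q$
for every $r\ge\lambda$.
\end{thm}

In class $\cC^\infty$, the composite function property holds exactly when the
image is semicoherent (\cite[Theorem 1.13]{BM3}), a condition strictly weaker than
being Nash. The next two results show that semicoherence does not suffice for
theorem \ref{thm1}.

\begin{thm}\label{thm3}
Let $M$ be compact and let $\vp:M\to\R^n$ be analytic, with image $X$ of pure
dimension. The following are equivalent:
\begin{enumerate}
\item[(a)] $X$ is Nash;
\item[(b)] every Gevrey function in $\cC^\infty_\vp(M)$ is of the form
$F\circ\vp$, with $F$ Gevrey of some order;
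\item[(c)] every analytic function in $\cC^\infty_\vp(M)$ is of that form.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm4}
For every sequence of positive integers $(r_m)_{m\ge1}$ there is an analytic
mapping $\vp$ from the $3$-torus to $\R^4$ such that
$\cC^\infty_\vp=\cC^\infty(\R^4)\circ\vp$, while
$\cC^{r_m}_\vp\not\subset\cC^m(\R^4)\circ\vp$ for every $m$.
\end{thm}

Already $\vp(x)=x^h$ shows that a constant factor must be lost. We do not
determine the least $\lambda$ for a given mapping, as \cite{Ba2} does for
reflection groups.

The central step is lemma \ref{uniform}. It recovers the $m$-jet of a formal
solution at $b$ from the $\kappa m$-jets of $f$, by a linear mapping of norm at
most $\eta(b)^{-m}$. The integer $\kappa$ and the subanalytic function $\eta>0$ do
not depend on $m$. Thus the {\L}ojasiewicz exponents can be fixed once for all
orders. None of the composite function theorems quoted above is used in the proof
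of theorem \ref{thm1}.

\section{Regular mappings and their fibers.}

We refer to \cite{BM2} and \cite{DM} for subanalytic geometry. A subanalytic
function will always mean a globally subanalytic one. The globally subanalytic
sets form a polynomially bounded o-minimal structure. In particular they are
stable under first order definitions, and they admit cell decompositions and
subanalytic choices. We also use the uniformization theorem
(\cite[Theorem 0.1]{BM2}): a compact subanalytic set is the image of a compact
analytic manifold of the same dimension under an analytic mapping.

\begin{defn}
A subanalytic set of pure dimension $k$ in $\R^n$ is \emph{Nash} if, near each
point of $\R^n$, it lies in an analytic set of dimension $k$. A general Nash
subanalytic set is a locally finite union of such sets. An analytic mapping of
generic rank $k$ near a point $a$ is \emph{regular} at $a$ if it sends a
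neighborhood of $a$ into an analytic germ of dimension $k$.
\end{defn}

Semianalytic sets are Nash. We denote by $\mathbf T^p$ the torus
$(\R/2\pi\mathbf Z)^p$.

\begin{lem}\label{reduction}
Under the hypotheses of theorem \ref{thm1}, there are a finite disjoint union $M'$
of copies of some $\mathbf T^p$ and an analytic mapping $u:M'\to M$ such that
$\vp\circ u$ is regular at every point and its image contains $\vp(M)\cap K$.
\end{lem}

\begin{proof}
The set $\vp(M)\cap K$ is covered by finitely many compact Nash sets
$Y\subset\vp(M)$ of pure dimension: intersect the pure dimensional pieces with an
open ball and take closures. Let $k=\dim Y$ and let $u:N\to M$ uniformize
$\vp^{-1}(Y)$. Discard the components of $N$ on which $\vp\circ u$ has generic rank
less than $k$. Their images have dimension less than $k$, so the image of the
remaining components is closed and dense in $Y$, hence equal to $Y$. On these
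components $\vp\circ u$ is regular. Cover them by finitely many closed coordinate
cubes, parametrize each cube by a torus by means of sines, and add dummy variables
to equalize the dimensions. The generic ranks do not change.
\end{proof}

Composition with $u$ sends $\cC^r_\vp$ continuously to $\cC^r_{\vp\circ u}$ and
preserves Gevrey classes. Formal composites are constant on the fibers. Therefore,
\emph{until theorem \ref{thm1} is proved, we assume that $M$ is a finite union of
copies of $\mathbf T^p$, that $\vp$ is everywhere regular, and that
$K=X=\vp(M)$.}

We use the maximum norm on $\C^n$, and $B(y,\rho)$ is the open complex polydisc of
center $y$ and radius $\rho$. Each torus has the corresponding flat distance $d$,
and distinct tori are at distance $2\pi$. On $M$ and on $\R^n$ we put
\[|f|_r=\max_{|\alpha|\le r}\,\sup|\partial^\alpha f|/\alpha!.\]
A function with compact support is Gevrey of order $1+\sigma$ when
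$|f|_r\le A^{r+1}r!^\sigma$ for some $A$ and all $r$.

\begin{lem}\label{fibers}
There are integers $s,\kappa_0\ge1$, subanalytic mappings $a_1,\ldots,a_s:X\to M$
and a subanalytic function $\eta_0:X\to(0,1/2]$ such that, for all $b\in X$:
\begin{enumerate}
\item the $a_i(b)$ lie in $\vp^{-1}(b)$, and each connected component of this
fiber contains one of them;
\item if $|\vp(x)-b|\le\eta_0(b)$, then
$d(x,\vp^{-1}(b))\le|\vp(x)-b|^{1/\kappa_0}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), decompose $\{(b,x)\mid\vp(x)=b\}$ into cells. The fibers of a cell over
$X$ are connected or empty. Choose a subanalytic section of each cell over its
projection, and extend it by a fixed subanalytic section of $\vp$.

For (2), let $\omega(b,\ve)=\sup\{d(x,\vp^{-1}(b))\mid|\vp(x)-b|\le\ve\}$. This
function is subanalytic, and for fixed $b$ it tends to $0$ with $\ve$. So it
vanishes for small $\ve$, or is equivalent to $c\,\ve^e$ with $c,e>0$. In a
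subanalytic family only finitely many exponents $e$ occur
(\cite[Proposition 5.2]{Mi}). Take $1/\kappa_0$ smaller than all of them. For each
$b$ we then have $\omega(b,\ve)\le\ve^{1/\kappa_0}$ on an interval $(0,\eta_0(b)]$,
and $\eta_0$ may be chosen subanalytic.
\end{proof}

Functions like $\eta_0$ are not continuous and need not be bounded away from zero.
The next lemma takes the place of an induction on strata.

\begin{lem}\label{selection}
Let $\eta:X\to(0,1/2]$ be subanalytic and let $\nu\ge1$ be an integer. There is an
integer $N$ such that for all $y\in X$ and $\delta\in(0,1/2]$ one can find
$b\in X$ and $\rho$ with
\begin{equation}\label{sel}
\delta^N\le\rho\le\min(\delta,\eta(b)),\qquad|y-b|<\rho^\nu.
\end{equation}
\end{lem}

\begin{proof}
Let $m(\delta)$ be the supremum of the $\ve$ such that the polydiscs
$B(b,\rho^\nu)$, with $b\in X$ and $\ve\le\rho\le\min(\delta,\eta(b))$, cover $X$.
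It is positive because $X$ is compact. It is a nondecreasing subanalytic function
of $\delta$, so $m(\delta)>\delta^N$ on $(0,1/2]$ for some $N$.
\end{proof}

\section{Eisenstein series and tame operators.}

We need power series whose coefficients depend on a parameter, with poles of order
growing at most linearly. Such series are classical in the study of families of
singularities. A closely related ring is applied to families of morphisms in
\cite{BCR}.

Fix an irreducible germ $V$ of complex analytic set, and an algebraic closure $\K$
of its field of meromorphic functions. Every finite subextension of $\K$ is the
field of meromorphic functions of a normal germ $V'$, finite and surjective over
$V$.

\begin{defn}
A family $(c_\iota)$ in $\K$, with weights $l_\iota\in\mathbf N$, is
\emph{moderate} if there are such a germ $V'$, a connected normal representative
$U$ of it, and a holomorphic function $h\not\equiv0$ on $U$ with $|h|\le1/2$, such
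that every $h^{l_\iota+1}c_\iota$ is the germ of a holomorphic function on $U$ of
modulus at most $1$.
\end{defn}

We write $H=1/|h|$. One may enlarge the field, shrink $U$, and replace $h$ by a
small multiple or a power. So finitely many moderate families can be given the
same $U$ and $h$, and finite families are moderate. By Riemann's extension theorem,
a family is moderate as soon as its members are holomorphic on $U\setminus\{h=0\}$
and satisfy $|c_\iota|\le H^{C(l_\iota+1)}$ there. Since $H\ge2$, numerical factors
$C^{l_\iota}$ do not matter. In the constructions below, new coefficients are
polynomials in the given ones, so only the bounds have to be checked.

\begin{defn}
The set $E_n$ of \emph{Eisenstein series} consists of the
$\sum G_\beta y^\beta\in\K[[y_1,\ldots,y_n]]$ such that $(G_\beta)$ is moderate
with weights $|\beta|$. An operator $S:\K[[x]]^a\to\K[[y]]^b$ is \emph{tame} if,
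for some $C$, it has the form
\[(Su)_\beta=\sum_{|\alpha|\le C(|\beta|+1)}S_{\beta\alpha}u_\alpha,\]
where the entries of the matrices $S_{\beta\alpha}$ form a moderate family with
weights $|\beta|$.
\end{defn}

The number of terms in this sum is polynomial in $|\beta|$. Hence sums and
composites of tame operators are tame, and tame operators preserve Eisenstein
series. Partial derivations and multiplication by an Eisenstein series are tame.
So is the substitution $G\mapsto G(\psi_1,\ldots,\psi_n)$, where the $\psi_i$ are
Eisenstein series without constant term. Indeed the coefficient of $x^\beta$ in
$\psi^\alpha$ vanishes for $|\alpha|>|\beta|$, and is at most $(CH^2)^{|\beta|}$
otherwise. In particular $E_n$ is a local ring, with maximal ideal $(y)$ and
completion $\K[[y]]$.

\begin{lem}\label{basic}
The inverse function theorem and the Weierstrass division theorem hold for
Eisenstein series, and $E_n$ is noetherian. For every $E_n$-linear mapping
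$Q:E_n^b\to E_n^a$ there is a tame operator $Q'$ such that $QQ'Q=Q$.
\end{lem}

\begin{proof}
For the inverse function theorem we may assume that $\psi\in E_n^n$ is tangent to
the identity. The coefficients of $h^{-3}\psi(h^3y)$ have modulus at most $1$. By
Cauchy's majorants, those of its formal inverse are at most $C^{|\beta|}$. Undoing
the change of scale gives an Eisenstein series.

The other statements come from the division algorithm of Grauert and Hironaka. Give
the monomial $y^\alpha e_j$ of $\K[[y]]^a$ the weight $w=\sum l_i\alpha_i+l'_j$,
where the $l_i,l'_j$ are positive and linearly independent over $\mathbf Q$. Let
$\Psi_1,\ldots,\Psi_m\in E_n^a$, and normalize them so that the term of least
weight in $\Psi_i$ is a monomial $\mu_i$ with coefficient $1$. Split any $F$ as
$\sum q_i(F)\mu_i+q_0(F)$ by assigning each term to the first $\mu_i$ that divides
it, and to $q_0(F)$ if there is none. The operator
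$LF=\sum q_i(F)(\mu_i-\Psi_i)$ raises weights by at least a fixed positive amount.
With $F'=\sum_{k\ge0}L^kF$ we get
\[F=\sum_i q_i(F')\Psi_i+q_0(F').\]

At a point of $U\setminus\{h=0\}$ consider the norm
$\|F\|=\sum_\mu|F_\mu|H^{-Nw(\mu)}$. There is $c>0$ such that the monomials $\mu$
of $\Psi_i-\mu_i$ satisfy $w(\mu)-w(\mu_i)\ge c(\deg\mu+1)$. So for a large $N$,
independent of the point, $\|\Psi_i-\mu_i\|\le\frac12\|\mu_i\|$ and $\|L\|\le1/2$.
If $F$ is a monomial, the coefficient of $y^\beta$ in $q_i(F')$ is therefore at most
$2H^{Nw(y^\beta\mu_i)}$, and it vanishes unless $w(F)\le w(y^\beta\mu_i)$. Thus the
quotients, and with them the remainder, are tame functions of $F$.

Weierstrass division is the case $a=m=1$ with $l_n$ small. Given a submodule of
$E_n^a$, Dickson's lemma provides elements $\Psi_i$ of it such that the initial
monomial of every nonzero element is divisible by some $\mu_i$. All elements of the
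submodule then have remainder zero, so $E_n$ is noetherian. If the submodule is the
image of $Q$, write $\Psi_i=Qv_i$ and put $Q'F=\sum q_i(F')v_i$.
\end{proof}

The usual consequences of Weierstrass division follow, with the same proofs as for
convergent series (\cite{GR}). The ring $E_n$ is regular and henselian. Call
\emph{Eisenstein domain} a quotient $R$ of some $E_n$ by a prime ideal. After a
linear change of variables, $R$ is a finite extension of $E_k$, where $k=\dim R$.
Conversely, a domain that is a finite extension of $E_k$ is an Eisenstein domain:
it is local, and generated by roots of distinguished polynomials. By Krull's
intersection theorem, local homomorphisms of $\K$-algebras between these rings are
given by substitutions.

Finally, $E_n$ is excellent, by \cite[Theorem 102]{Ma}. That theorem applies to any
regular local ring of dimension $n$ with a coefficient field of characteristic zero
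and with derivations $\partial_i$ over that field and elements $y_j$ such that
$\partial_iy_j=\delta_{ij}$, $1\le i,j\le n$.

\begin{defn}
Let $R$ be an Eisenstein domain and $\psi:R\to E_p$ a local homomorphism of
$\K$-algebras. The \emph{rank} of $\psi$ is the dimension of the span of the
differentials $d\psi(G)$, $G\in R$, over the fraction field of $E_p$. We call $\psi$
a \emph{chart} of $R$ if its rank equals $\dim R$.
\end{defn}

By differentiating minimal polynomials we see that a finite extension inside $E_p$
does not enlarge this span. Hence the rank of $\psi$ is at most
$\dim(R/\ker\psi)$, and a chart is injective. For the same reason, a chart of $R$
restricts to a chart of every Eisenstein subdomain over which $R$ is finite.

\section{Some inversion properties.}

We show that a chart can be inverted by a tame operator. When $V$ is a point this
is a form of theorems of Gabrielov (\cite{Ga}) and Izumi (\cite{Iz1}). What we need
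is the control of the parameter. Domains of dimension $0$ are equal to $\K$ and
present no difficulty, so we leave them aside in the proofs.

The first lemma uses the substitution of Tougeron's implicit function theorem
(\cite{To1}).

\begin{lem}\label{smooth}
Every chart $\psi:E_k\to E_p$ has a tame left inverse.
\end{lem}

\begin{proof}
View $\psi$ as a vector of $k$ series in $x=(x',x'')$, where
$x'=(x_1,\ldots,x_k)$ and $J=\det(\partial\psi/\partial x')\ne0$. Let $J^*$ be the
adjugate matrix. Taylor's formula gives
\[\psi(x'+JJ^*w,x'')=\psi(x)+J^2\,(w+\Theta(x,w)),\]
where $\Theta$ is Eisenstein and of order at least $2$ in $w$. By lemma \ref{basic}
the equation $w+\Theta(x,w)=v$ has an Eisenstein solution $w(x,v)$. So a tame
substitution transforms $G(\psi(x))$ into
\[G(\psi(x)+J^2v)=\sum_\beta J^{2|\beta|}\,
\frac{\partial^\beta G}{\beta!}(\psi(x))\,v^\beta.\]
Let $cx^\gamma$ be the initial term of $J$, for weights as in lemma \ref{basic}. The
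coefficient of $x^{2|\beta|\gamma}v^\beta$ in this series is $c^{2|\beta|}G_\beta$.
Extracting these coefficients and dividing them by $c^{2|\beta|}$ is a tame
operation.
\end{proof}

The next lemma is the main point. The idea of carrying information along compact
exceptional curves goes back to Gabrielov and Izumi (\cite{Ga}, \cite{Iz2}). Here a
residue formula does the carrying, and this makes it linear and tame.

\begin{lem}\label{charts}
Every Eisenstein domain $R$ has a chart. If $\psi$ and $\psi'$ are two charts of
$R$, there is a tame operator $L$ such that $\psi'=L\psi$.
\end{lem}

\begin{proof}
Let $R$ be a quotient of $E_n$, of dimension $k$. Since $R$ is excellent of
characteristic zero, it has a nonzero ideal $I$ whose blowing-up
$Z\to\operatorname{Spec}R$ is regular (\cite{Hi}, \cite[Theorem 1.1]{Te}). The closed
fiber $Z_0$ is a projective scheme over $\K$. The ring $H^0(Z,\cO_Z)$ is a domain
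finite over the henselian ring $R$, so it is local. By Zariski's connectedness
theorem, $Z_0$ is connected.

\emph{Step 1: the chart at a closed point $\xi$ of $Z_0$.}
The ring $\cO_\xi=\cO_{Z,\xi}$ is regular with residue field $\K$, and it has
dimension $k$ by the dimension formula. It is the quotient of a ring
$E_n[t_1,\ldots,t_m]_{(y,t)}\subset E_{n+m}$ by a part $g$ of a regular system of
parameters. Let $z=(z_1,\ldots,z_k)$ be regular parameters of $\cO_\xi$, and lift
them. The jacobian matrix of $(g,z)$ with respect to $(y,t)$ is invertible. This has
two consequences.

First, $E_{n+m}/(g)$ is the ring $E_k$ in the variables $z$, by the inverse function
theorem. So Taylor expansion in $z$ is an injection $\psi_\xi:\cO_\xi\to E_k$. Its
restriction to $R$ is a chart, because the $z_j$ are quotients of elements of $R$.
Another choice of $z$ modifies $\psi_\xi$ by an invertible Eisenstein substitution.

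Second, inverting the jacobian matrix gives derivations
$\partial_j=\partial/\partial z_j$ of $\cO_\xi$. They satisfy the chain rule
$\partial_jG=\sum_i(\partial G/\partial y_i)\,\partial_jy_i$ for $G\in E_n$. By
Noether normalization, the derivations of the fraction field of $R$ that satisfy
the chain rule form a vector space of dimension at most $k$. Among them, the
$\partial_j$ are therefore determined by the relations $\partial_jz_i=\delta_{ij}$.

\emph{Step 2: if $\xi\ne\xi'$ lie on an irreducible curve $\Gamma\subset Z_0$, then
$\psi_{\xi'}=L\psi_\xi$ on $R$, with $L$ tame.}
In an affine open set containing both points, choose $z_1,\ldots,z_k$ that are
regular parameters at $\xi$ and at $\xi'$. By step 1 the two points give the same
derivations $\partial_j$. Let $\widetilde\Gamma$ be the normalization of $\Gamma$, a
smooth projective curve, and choose points $o,o'$ on it above $\xi,\xi'$. For
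$G\in R$, let $u_\beta$ be the rational function on $\widetilde\Gamma$ induced by
$\partial^\beta G/\beta!$. It is regular at $o$ and at $o'$, and $u_\beta(o')$ is the
coefficient of $z^\beta$ in $\psi_{\xi'}(G)$.

We bound the poles of $u_\beta$. Cover $\Gamma$ by finitely many affine open sets
$\operatorname{Spec}R[b_1,\ldots,b_m]$ of $Z$ that meet it. The local ring of $Z$ at
the generic point of $\Gamma$ is a localization of $\cO_\xi$, so it is stable under
the $\partial_j$. On each of these open sets, the $\partial_jy_i$ and
$\partial_jb_i$ thus have a common denominator $e$ that does not vanish identically
on $\Gamma$. By the chain rule, $e\,\partial_j$ preserves the regular functions on
that set. By induction $e^{2|\beta|}\partial^\beta G$ is regular there. Hence there
is an effective divisor $D$ on $\widetilde\Gamma$, independent of $G$ and $\beta$,
such that the poles of $u_\beta$ are bounded by $|\beta|D$. We may remove $o$ and
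$o'$ from $D$.

The curve $\widetilde\Gamma\setminus\{o\}$ is affine, so it carries a regular
function $w$ that vanishes on the divisor $D$ and has $w(o')=1$. By Riemann--Roch
there is a differential $\omega$ whose only poles are simple poles at $o$ and $o'$,
with residue $1$ at $o'$. The differential $w^{|\beta|}u_\beta\,\omega$ is regular
outside these two points. The residue theorem gives
\begin{equation}\label{residue}
u_\beta(o')=-\Res_o\big(w^{|\beta|}u_\beta\,\omega\big).
\end{equation}

Let $\tau$ be a local parameter at $o$. The argument of step 1, with $n=0$, shows
that functions regular at $o$ have Eisenstein expansions in $\tau$. Write
$z=\gamma(\tau)$, $w=\tau^{-d}w_0(\tau)$ with $d\ge0$, and
$\omega=\omega_0(\tau)\,d\tau/\tau$. By Taylor's formula,
\[\sum_\beta u_\beta(\tau)v^\beta=\psi_\xi(G)(\gamma(\tau)+v),\]
which is a tame function of $\psi_\xi(G)$. The residue in \eqref{residue} is the
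coefficient of $\tau^{d|\beta|}v^\beta$ in the product of this series by
$w_0^{|\beta|}\omega_0$. The coefficients of $w_0^{|\beta|}\omega_0$ of order at most
$d|\beta|$ are bounded by $H^{C(|\beta|+1)}$. So \eqref{residue} defines a tame
operator $L$.

Any two closed points of the connected projective scheme $Z_0$ are joined by a
finite chain of irreducible curves. The lemma therefore holds for the charts
$\psi_\xi$.

\emph{Step 3: an arbitrary chart $\psi:R\to E_p$.}
Let $\pi$ be the chart of $E_p$ given by $x_1\mapsto x_1$ and
$x_j\mapsto x_1(c_j+x_j)$ for $j>1$. For generic $c_j\in\K$, the chart $\pi\psi$
sends each of finitely many nonzero generators of $I$ to a unit times a power of
$x_1$. By the universal property of blowing-up, $\pi\psi$ extends to a local
homomorphism $\cO_\xi\to E_p$ for some closed point $\xi\in Z_0$. Thus
$\pi\psi=\theta\psi_\xi$, where $\theta:E_k\to E_p$ substitutes for the $z_j$ their
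images. Since $\pi\psi$ has rank $k$, so has $\theta$. By lemma \ref{smooth}, $\pi$
and $\theta$ have tame left inverses. Each of $\psi$ and $\psi_\xi$ is then obtained
from the other by a tame operator, and step 2 completes the proof.
\end{proof}

\begin{lem}\label{inverse}
Let $\Phi_1,\ldots,\Phi_s:E_n\to E_p$ be substitutions such that each $\Phi_i$
induces a chart of $E_n/\ker\Phi_i$. Put $\Phi=(\Phi_1,\ldots,\Phi_s)$. There is a
tame operator $S:E_p^s\to E_n$ with $\Phi S\Phi=\Phi$.
\end{lem}

\begin{proof}
First let $s=1$, and let $\psi$ be the induced chart of $R=E_n/\ker\Phi$. Write $R$
as a finite extension of $E_k$, generated as a module by monomials
$\mu_1,\ldots,\mu_m$. Let $\iota_1,\ldots,\iota_d$ be the embeddings over $E_k$ of $R$
in an algebraic closure of its fraction field. Their images generate an Eisenstein
domain $R'$, finite over $E_k$. Let $\chi$ be a chart of $R'$. Since $E_k$ is normal,
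the trace $\Tr$ maps $R$ to $E_k$, and
\[\chi\big(\Tr(G\mu_j)\big)=\sum_{l=1}^d\chi\iota_l(\mu_j)\cdot\chi\iota_l(G).\]
Each $\chi\iota_l$ is a chart of $R$, and $\chi|E_k$ is a chart of $E_k$. By lemmas
\ref{charts} and \ref{smooth}, the vector $t(G)=(\Tr(G\mu_j))_j\in E_k^m$ is a tame
function of $\psi(G)$.

This vector lies in the image of the matrix $Q=(\Tr(\mu_i\mu_j))$. Take $Q'$ as in
lemma \ref{basic}, and put $(G_i)=Q't(G)$. Then $\sum G_i\mu_i$ has the same vector of
traces as $G$. The trace form is nondegenerate, so $\sum G_i\mu_i=G$ in $R$. This
settles the case $s=1$.

In general we thus have tame operators $S_i$ with $S_i\Phi_iG\equiv G$ modulo
$\ker\Phi_i$. Let $g_{i1},g_{i2},\ldots$ be finitely many generators of $\ker\Phi_i$,
and consider the $E_n$-linear mapping
\[Q_1\big(G,(v_{ij})\big)=\Big(G+\sum_jv_{ij}g_{ij}\Big)_{1\le i\le s}.\]
Its image contains $(S_i\Phi_iG)_i$ for every $G$. Let $Su$ be the first component of
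$Q_1'((S_iu_i)_i)$. Then $S\Phi G\equiv G$ modulo every $\ker\Phi_i$.
\end{proof}

We return to the regular mapping $\vp$. For $t=(a_1,\ldots,a_s)\in M^s$ define
\[\Phi_t:\R[[y]]\to\R[[x]]^s,\qquad
\Phi_tG=\big(G(\vp(a_i+x)-\vp(a_i))\big)_{1\le i\le s}.\]

\begin{lem}\label{uniform}
There are an integer $\kappa$ and a subanalytic function $\eta_1:M^s\to(0,1/2]$ with
the following property. For every $t\in M^s$ there is a linear mapping
$S:\R[[x]]^s\to\R[[y]]$ such that $\Phi_tS\Phi_t=\Phi_t$ and, for all $\beta$,
\[(Su)_\beta=\sum_{i}\sum_{|\alpha|\le\kappa|\beta|}S_{\beta,i\alpha}\,u_{i,\alpha},
\qquad\sum_{i,\alpha}|S_{\beta,i\alpha}|\le\eta_1(t)^{-|\beta|}.\]
\end{lem}

\begin{proof}
If the assertion holds on finitely many subanalytic sets, it holds on their union.
By compactness it is enough to prove it near a point $t^0=(a^0_i)$. We prove it for
the real points near $t^0$ of any complex analytic germ $V\subset(\C^{ps},t^0)$, by
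induction on $\dim V$. We may assume $V$ irreducible, and we use the field $\K$
attached to it.

By Cauchy's estimates, the series $\vp(a_i+x)-\vp(a_i)$, with coefficients viewed as
functions of $t\in V$, are Eisenstein. They define substitutions
$\Phi_i:E_n\to E_p$. Let $k$ be the generic rank of $\vp$ near $a_i^0$. Some minor of
order $k$ has a nonzero Taylor series at $a^0_i$, so $\Phi_i$ has rank at least $k$.
Since $\vp$ is regular, there are linear coordinates and, for $j>k$, monic
polynomials $P_j(y_1,\ldots,y_k;y_j)$ in $y_j$, with coefficients holomorphic near
$\vp(a_i^0)$, such that $P_j\circ\vp=0$ near $a_i^0$. The series $P_j(\vp(a_i)+y)$
belong to $\ker\Phi_i$, and they are monic in $y_j$ over $E_k$. Hence
$\dim E_n/\ker\Phi_i\le k$, and $\Phi_i$ induces a chart.

Lemma \ref{inverse} gives a tame $S$, whose entries are moderate for some $V'$, $U$
and $h$. The equality $\Phi S\Phi=\Phi$ is a family of identities, each involving
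finitely many entries. They hold on the whole of $U\setminus\{h=0\}$, since $U$ is
irreducible. The function $h$ is integral over the local ring of $V$, so it divides a
nonzero element $h_0$ of that ring, and we may assume $|h_0|\le|h|$ near the base
point. Every $t\in V$ near $t^0$ has a preimage near that point. If $h_0(t)\ne0$,
evaluation at this preimage gives a complex matrix $S$ with $\Phi_tS\Phi_t=\Phi_t$.
Its entries in row $\beta$ are at most $|h_0(t)|^{-|\beta|-1}$, and they vanish for
$|\alpha|>C(|\beta|+1)$.

For real $t$ we take the real part of $S$. The rows with $\beta\ne0$ then satisfy the
required conditions with $\kappa\ge2C$ and $\eta_1=c|h_0|^2$, where $c>0$ is small.
Since $S\Phi_tG$ and $G$ have the same constant term, we may replace row $0$ by
$u\mapsto u_{1,0}$ without changing $S\Phi_t$. The induction hypothesis applies to
$V\cap\{h_0=0\}$.
\end{proof}

\section{Proof of Theorem 1.1.}

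We take the points $a_i=a_i(b)$ of lemma \ref{fibers}. (The use of one point in each
component of a fiber is borrowed from \cite{BM3}.) Let $S_b$ be the operator of lemma
\ref{uniform} at $t=(a_1,\ldots,a_s)$. We regard its values as series in powers of
$y-b$. We may assume $\kappa\ge\max(3,\kappa_0)$. Put
\[\eta(b)=\min(\eta_0(b),\eta_1(t)),\qquad\nu=\kappa(2\kappa+1)+1,\]
and let $N$ be given by lemma \ref{selection}. The letter $C$ denotes constants
$\ge1$ that do not depend on the functions, points, scales or orders of
differentiation. For a formal composite $f$, we denote by $g$ the function on $X$
such that $f=g\circ\vp$.

Let $0<\rho\le\eta(b)$. Since $2\rho^\nu\le\rho^{\kappa(2\kappa+1)}$, lemma
\ref{fibers} gives
\begin{equation}\label{near}
|\vp(x)-b|\le2\rho^\nu\ \Longrightarrow\ d(x,\vp^{-1}(b))\le\rho^{2\kappa+1}.
\end{equation}
Lemma \ref{uniform} gives
\begin{equation}\label{coef}
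|u_{i,\alpha}|\le\Lambda\rho^{-|\alpha|}\ \text{ for }|\alpha|\le\kappa|\beta|
\quad\Longrightarrow\quad|(S_bu)_\beta|\le\Lambda\rho^{-(\kappa+1)|\beta|}.
\end{equation}
If the bound on $u$ holds for all $\alpha$, then $S_bu$ converges on
$B(b,\rho^{\kappa+2})$ and is bounded there by $2^n\Lambda$. Note also that
\eqref{sel} implies
\[B(y,\delta^{N\nu})\subset B(b,2\rho^\nu)\subset B(b,\rho^{2\kappa+2}).\]
We write $\mathcal H(y,\ve)$ for the space of bounded holomorphic functions on
$B(y,\ve)$ that are real at real points, with the supremum norm.

\subsection*{Local approximate solutions.}

Let $0<\delta\le1/2$. A \emph{field at scale $\delta$} is a family $u=(u_a)_{a\in M}$
of real power series such that
$\|u\|_\delta=\sup_{a,\alpha}|u_{a,\alpha}|\delta^{|\alpha|}$ is finite. We say that
it \emph{approximates $f$ to order $r$ with constant $\Lambda$} if
$\|u\|_\delta\le\Lambda$, $|f|_r\le\Lambda$, and
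\[|u_{a,\alpha}-\partial^\alpha f(a)/\alpha!|\le\Lambda\delta^{r-|\alpha|}
\qquad(a\in M,\ |\alpha|\le r).\]

\begin{lem}\label{local}
Put $N_1=N\nu$. For every $y\in X$ and $\delta\in(0,1/2]$ there is a linear mapping
$G_{y,\delta}$, of norm at most $2^n$, from fields at scale $\delta$ to
$\mathcal H(y,\delta^{N_1})$, with the following property. If $u$ approximates
$f\in\cC^r_\vp$ to order $r\ge1$ with constant $\Lambda$, then
\[|G_{y,\delta}(u)-g|\le C^r\Lambda\delta^r\quad\text{on }X\cap B(y,\delta^{N_1}).\]
\end{lem}

\begin{proof}
Choose $b$ and $\rho$ as in \eqref{sel}, and put
$G=G_{y,\delta}(u)=S_b(u_{a_1},\ldots,u_{a_s})$. The bound on the norm follows from
\eqref{coef}.

Let $P$ be a polynomial such that $f-P\circ\vp$ is $r$-flat on $\vp^{-1}(b)$. Applying
$S_b$ to the Taylor series of $P\circ\vp$ at the $a_i$, we get a series $G^*$. It is
convergent, by \eqref{coef} with a smaller $\rho$. Since $\Phi_tS_b\Phi_t=\Phi_t$, the
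germs of $G^*\circ\vp$ and $P\circ\vp$ agree at each $a_i$. The set of points of the
fiber where two analytic germs agree is open and closed, so they agree along the
whole fiber. Let $l=[r/\kappa]$ and let $Q$ be the Taylor polynomial of degree $l$ of
$G^*$. Then $f-Q\circ\vp$ is $l$-flat on $\vp^{-1}(b)$.

The coefficients of $Q$ depend only on the $r$-jets of $P\circ\vp$ at the $a_i$, which
are those of $f$. So \eqref{coef} gives, for $|\beta|\le l$,
\[|G_\beta-Q_\beta|\le\Lambda\delta^r\rho^{-(\kappa+1)|\beta|},\qquad
|Q_\beta|\le2\Lambda\rho^{-(\kappa+1)|\beta|}.\]
As $\kappa(l+1)>r$ and $\rho\le\delta$, on $B(b,\rho^{2\kappa+2})$ we obtain
\[|G-Q|\le\Lambda\delta^r\sum_{|\beta|\le l}\rho^{(\kappa+1)|\beta|}
+\Lambda\sum_{|\beta|>l}\rho^{(\kappa+1)|\beta|}\le2^{n+1}\Lambda\delta^r.\]

Next, $l+1\le r$, and Cauchy's estimates on a fixed complex neighborhood of $M$ give
$|f-Q\circ\vp|_{l+1}\le C^r\Lambda\rho^{-(\kappa+1)l}$. If $|\vp(x)-b|\le2\rho^\nu$,
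then \eqref{near} and Taylor's formula yield
\[|f(x)-Q(\vp(x))|\le C^r\Lambda\rho^{(2\kappa+1)(l+1)-(\kappa+1)l}
\le C^r\Lambda\delta^r.\]
The two estimates together prove the lemma.
\end{proof}

\subsection*{Functions that are small on the image.}

Two local solutions are close to each other on $X$, but not necessarily off $X$. The
next lemma replaces their difference by a function that is small everywhere. Fix
$\ve_0\le1/4$ such that $\vp$ is holomorphic for $|\operatorname{Im}x|\le\ve_0$, with
Lipschitz constant at most $1/(2\ve_0)$.

\begin{lem}\label{small}
Put $N_2=3N\nu$. For every $y\in X$ and $\ve\in(0,\ve_0]$ there is a linear mapping
$\mathcal H(y,\ve)\ni D\mapsto D^\flat\in\mathcal H(y,\ve^{N_2})$ such that
$D^\flat=D$ on $X\cap B(y,\ve^{N_2})$ and, for all $r\ge1$,
\[\|D^\flat\|\le C^r\Big(\sup_{X\cap B(y,\ve)}|D|+\ve^r\|D\|\Big).\]
\end{lem}

\begin{proof}
Choose $b$ and $\rho$ as in \eqref{sel} with $\delta=\ve^3$. Let $u_i$ be the Taylor
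series of $D\circ\vp$ at $a_i$, and put $D^\flat=S_b(u_1,\ldots,u_s)$. Denote by
$\Lambda$ the quantity in parentheses in the statement.

The mapping $\vp$ sends the complex polydisc of center $a_i$ and radius $\ve^2$ into
$B(y,\ve)$. Hence $|u_{i,\alpha}|\le\|D\|\ve^{-2|\alpha|}$, and
\[\sum_{|\alpha|\ge r}|u_{i,\alpha}|\ve^{3|\alpha|}\le C^r\ve^r\|D\|.\]
It follows that the polynomial $\sum_{|\alpha|<r}u_{i,\alpha}\ve^{3|\alpha|}x^\alpha$
is at most $C^r\Lambda$ on $[-1,1]^p$. The coefficients of a polynomial of degree less
than $r$ are at most $C^r$ times its supremum on this cube, as one sees by expanding
it in Chebyshev polynomials. So
$|u_{i,\alpha}|\le C^r\Lambda\ve^{-3|\alpha|}\le C^r\Lambda\rho^{-|\alpha|}$ for all
$\alpha$. By \eqref{coef}, $D^\flat$ converges on $B(b,\rho^{\kappa+2})$ and satisfies
the announced bound there.

Both $D^\flat\circ\vp$ and $D\circ\vp$ are analytic on the open set
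$\{x\in M\mid d(x,\vp^{-1}(b))<\rho^{\kappa+3}\}$, and they have the same germ at each
$a_i$. Every component of this set contains a component of the fiber, hence some
$a_i$. So the two functions agree on it. By \eqref{near} and the inequality
$2\kappa+1>\kappa+3$, this set contains the preimage of $B(y,\ve^{N_2})$.
\end{proof}

\subsection*{Passing from one scale to the next.}

We build the solution as a telescoping series of approximations, in the spirit of the
extension operator of Paw\l ucki and Ple\'sniak (\cite{PP}).

Fix $\sigma>0$. From now on $C$ may depend on $\sigma$. By a \emph{partition at scale}
$\ve\le1$ we mean a finite family of functions $\chi_y\ge0$, indexed by points
$y\in X$ (repetitions allowed), such that $\sum\chi_y=1$ on $X$, the support of
$\chi_y$ is a compact subset of $\R^n\cap B(y,\ve)$, each point lies in at most $C$
supports, and
\[|\chi_y|_m\le C^{m+1}m!^\sigma\ve^{-m}\qquad(m\ge0).\]
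One obtains it by rescaling a Gevrey partition of unity made of lattice translates of
one function, and keeping the functions whose support meets $X$.

Put
\[\delta_j=2^{-j},\qquad\ve_j=\delta_j^{N_1},\qquad e_j=\ve_{j+1}/4,\qquad
\theta_j=e_j^{N_2}/2.\]
There is an integer $N_3$, independent of $\sigma$, with $\theta_j\ge\delta_j^{N_3}$
for all $j\ge1$. We will prove the theorem with
\[\lambda=N_3+1.\]
Let $j_0\ge1$ be such that $e_{j_0}\le\ve_0$. For $j\ge j_0$ choose a partition
$(\chi_{j,y})$ at scale $\ve_j/2$ and a partition $(\zeta_{j,z})$ at scale $\theta_j$.

Suppose that a field $u^j$ at scale $\delta_j$ is given for each $j\ge j_0$. Put
\[F_j=\sum_y\chi_{j,y}\,G_{y,\delta_j}(u^j).\]
Consider the triples $(y,y',z)$ such that
$\chi_{j,y}\,\chi_{j+1,y'}\,\zeta_{j,z}\not\equiv0$. For such a triple,
$B(z,e_j)\subset B(y,\ve_j)\cap B(y',\ve_{j+1})$, so that
\[D_{y,y',z}=G_{y',\delta_{j+1}}(u^{j+1})-G_{y,\delta_j}(u^j)\in\mathcal H(z,e_j).\]
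Lemma \ref{small} gives $D^\flat_{y,y',z}\in\mathcal H(z,2\theta_j)$, and we put
\[W_j=\sum_{y,y',z}\chi_{j,y}\,\chi_{j+1,y'}\,\zeta_{j,z}\,D^\flat_{y,y',z}.\]
The functions $F_j$ and $W_j$ are smooth with compact support, they depend linearly on
the fields, and $W_j=F_{j+1}-F_j$ on $X$.

Assume that $u^j$ and $u^{j+1}$ both approximate $f\in\cC^r_\vp$ to order $r\ge1$ with
constant $\Lambda$. By lemma \ref{local}, $D_{y,y',z}$ is at most $2^{n+1}\Lambda$ on
$B(z,e_j)$ and at most $C^r\Lambda\delta_j^r$ on $X\cap B(z,e_j)$. Since
$e_j\le\delta_j$, lemma \ref{small} gives $\|D^\flat_{y,y',z}\|\le C^r\Lambda\delta_j^r$.
With Cauchy's estimates and Leibniz' formula we obtain, for all $m\ge0$,
\begin{equation}\label{main}
\sup_X|F_j-g|\le C^r\Lambda\delta_j^r,\qquad
|W_j|_m\le C^{r+m}m!^\sigma\Lambda\,\delta_j^{\,r-N_3m}.
\end{equation}
The solution will be
\begin{equation}\label{series}
F=F_{j_0}+\sum_{j\ge j_0}W_j.
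\end{equation}
On $X$ the partial sums of this series are the $F_j$. It remains to choose the fields.

\subsection*{Finite classes.}

Take $\sigma=1$. Let $k$ be a real Schwartz function on $\R^p$ whose Fourier transform
is supported in $[-1,1]^p$ and equals $1$ near $0$. Put
$k_\delta(x)=\delta^{-p}k(x/\delta)$, and on each torus let $f_\delta=k_\delta*f$.
Bernstein's inequality gives
$|\partial^\alpha f_\delta|\le C\delta^{-|\alpha|}|f|_0$ for all $\alpha$. Since $k$ has
integral $1$ and all its other moments vanish, Taylor's formula gives
\[|\partial^\alpha(f_\delta-f)|\le c_r\,\delta^{r-|\alpha|}|f|_r\qquad(|\alpha|\le r),\]
with $c_r$ depending only on $r$.

Let $u^j$ be the field of Taylor series of $f_{\delta_j}$. It depends linearly on $f$
and does not depend on $r$. If $f\in\cC^r_\vp$, it approximates $f$ to order $r$ with
constant $c'_r|f|_r$. For $r\ge1$ and $m=[r/\lambda]$ we have $r-N_3m\ge1$. By
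\eqref{main} the series \eqref{series} converges in $\cC^m(\R^n)$, its sum equals $g$
on $X$, and $|F|_m\le c''_r|f|_r$. Putting $Tf=F$ proves (1) for all finite $r$, hence
also for $r=\infty$.

\subsection*{Gevrey classes.}

Let $f\in\cC^\infty_\vp$ satisfy $|f|_r\le A^{r+1}r^{\sigma r}$ for all $r$, with
$A\ge1$. Let $C$ be the constant of \eqref{main}, and put $c=1/(3CA)$ and
$r_j=[(c/\delta_j)^{1/\sigma}]$. Increase $j_0$ so that $r_{j_0}\ge1$. Let $u^j$ be the
field of Taylor polynomials of $f$ of degree $r_j$.

As $Ar_j^\sigma\delta_j\le1$, we have $\|u^j\|_{\delta_j}\le A$. So $u^j$ and $u^{j+1}$
approximate $f$ to order $r_j$ with constant $\Lambda=A^{r_j+1}r_j^{\sigma r_j}$, and
$C^{r_j}\Lambda\delta_j^{r_j}\le A\,3^{-r_j}$. By \eqref{main}, $F_j$ tends to $g$ on
$X$. Since $1/\delta_j\le(r_j+1)^\sigma/c$, we also get
\[|W_j|_m\le A\,C^mc^{-N_3m}\,m!^\sigma\,3^{-r_j}(r_j+1)^{\sigma N_3m}.\]
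Now $\sum_j3^{-r_j/2}$ is finite, and
$\sup_{x\ge0}3^{-x/2}(x+1)^{\sigma N_3m}\le A_1^{m+1}m!^{\sigma N_3}$ for some $A_1$.
Hence $\sum_j|W_j|_m\le A_2^{m+1}m!^{\lambda\sigma}$. The function $F_{j_0}$ is Gevrey
of order $1+\sigma$. Thus \eqref{series} is a solution of Gevrey order
$1+\lambda\sigma$, and theorem \ref{thm1} is proved. \qed

\subsection*{Algebraic systems: proof of theorem \ref{thm2}.}

Dividing $f$ and $A$ by $1+\sum A_{ij}^2$, we may assume $A$ bounded. Embed $\R^N$ in
the sphere $S^N$ and $\R^n$ in $S^n\subset\R^{n+1}$ by stereographic projection. With
$\tau$ a row vector, let $Y$ be the closure of
\[\{(x,\tau,\vp(x),\tau A(x))\mid x\in M,\ \tau\in[-1,1]^p\}\]
in $S^N\times\R^p\times S^n\times\R^q$. It is compact and semialgebraic. Uniformize it
by an analytic mapping $(x,\tau,y,z):M'\to Y$, with $M'$ compact. The mapping
$\vp'=(y,z):M'\to\R^{n+1+q}$ has a semialgebraic image. Theorem \ref{thm1} gives an
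integer $\lambda'$ and an operator $T'$ for $\vp'$ and $K=\vp'(M')$. Since $\vp$ is
proper, on the open subset $\{y\ne\infty\}$ of $M'$ we have $x\in M$, $y=\vp(x)$ and
$z=\tau A(x)$.

Let $\chi$ be a smooth function with compact support in $\R^n$, and let
$f\in\cC^r_{\vp,A}$ with $r\ge\lambda'$. Put $f'=\chi(y)\,\tau f(x)$, extended by zero
to $M'$. If $f-A\cdot(P\circ\vp)$ is $r$-flat on $\vp^{-1}(b)$, then
$f'-\chi(y)\,zP(y)$ is $r$-flat on $\{y=b\}$. Near $\{y=\infty\}$ the function $f'$
vanishes. Hence $f'\in\cC^r_{\vp'}(M')$, and $F'=T'f'$ satisfies
\[F'(\vp(x),\tau A(x))=\chi(\vp(x))\,\tau f(x)\qquad(x\in M,\ \tau\in[-1,1]^p).\]
Let $F_\chi(y)$ be the gradient of $F'$ with respect to $z$ at $(y,0)$. Differentiating
in $\tau$ at $0$ gives $(\chi\circ\vp)f=A\cdot(F_\chi\circ\vp)$. The class of $F_\chi$
is $[r/\lambda']-1\ge[r/(2\lambda')]$, and $\lambda'$ does not depend on $\chi$. Choose
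a locally finite family $(\chi_i)$ with $\sum\chi_i^2=1$. Then $\lambda=2\lambda'$ and
$Tf=\sum\chi_iF_{\chi_i}$ have the required properties. \qed

\section{Converse and Counter Example.}

\subsection*{Proof of theorem \ref{thm3}.}

By theorem \ref{thm1}, (a) implies (b), and clearly (b) implies (c). Assume (c), and
let $k=\dim X$. We may suppose $k\ge1$.

In a complexification of $M$ choose neighborhoods $\Omega\Subset\Omega'$ of $M$, all of
whose components meet $M$, with $\vp$ holomorphic and bounded on $\Omega'$. Let
$\mathcal B$ be the closure of the set of $P\circ\vp$, $P$ a real polynomial, for the
supremum norm on $\Omega$. The elements of $\mathcal B$ restrict to analytic functions
in $\cC^\infty_\vp(M)$. Let $\mathcal G_j$ be the Banach space of smooth functions on
$\R^n$ such that $\sup_m|F|_m/(m+1)^{jm}$ is finite. Every Gevrey function with compact
support belongs to some $\mathcal G_j$.

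By (c) and a Gevrey cutoff, $\mathcal B$ is the union of the first projections of the
Banach spaces $\{(f,F)\in\mathcal B\times\mathcal G_j\mid f=F\circ\vp\text{ on }M\}$.
By Baire's theorem and the open mapping theorem, one of these projections is
surjective and open. So there are $j$ and $C$ such that every polynomial $P$ agrees on
$X$ with a smooth function $F$ satisfying
\begin{equation}\label{baire}
|F|_l\le C(l+1)^{jl}\sup_\Omega|P\circ\vp|\qquad(l\ge0).
\end{equation}

Fix $b\in X$. The Taylor series at $b$ of the smooth functions vanishing on $X$ form an
ideal $I$ of $\R[[y-b]]$. We claim that $k'=\dim\R[[y-b]]/I$ is at most $k$. Suppose
that $k'>k$. Give the polynomials of degree at most $l$ the euclidean norm of their
coefficients at $b$, and let $V_l$ be the orthogonal complement of the $l$-jets of $I$.
By the Hilbert--Samuel theorem $\dim V_l\ge c\,l^{k'}$, with $c>0$. If $P\in V_l$ has
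norm $1$ and $F=P$ on $X$, the $l$-jet of $F$ at $b$ has norm at least $1$. Thus
\eqref{baire} gives, for $l\ge2$,
\begin{equation}\label{lower}
\sup_\Omega|P\circ\vp|\ge l^{-Cl}.
\end{equation}

Let $\psi:N\to X$ be a uniformization. As in lemma \ref{reduction}, since $X$ has pure
dimension, we may assume that every component of $N$ has dimension $k$ and that $\psi$
has generic rank $k$ on it. Cover $N$ by finitely many coordinate cubes of radius
$1/2$, such that $\psi$ is holomorphic and bounded on the corresponding unit polydiscs.
Vanishing of $P\circ\psi$ to order $L$ at all the centers imposes at most $CL^k$ linear
conditions. So for large $l$ some $P\in V_l$ of norm $1$ satisfies them with
$L\ge c'l^{k'/k}$, $c'>0$.

By Schwarz's lemma $|P|\le C^l2^{-L}$ on $X$. Also $|P\circ\vp|\le C^l$ on $\Omega'$.
Since $M$ is not pluripolar in any component of $\Omega'$, the two constants theorem
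gives $\sup_\Omega|P\circ\vp|\le C^l2^{-\theta L}$, with $\theta>0$ independent of $l$.
For large $l$ this contradicts \eqref{lower}, and the claim follows.

Let $a\in\psi^{-1}(b)$. The ideal of formal relations among the components of $\psi$ at
$a$ contains $I$, so the quotient by this ideal has dimension at most $k$. Gabrielov's
rank theorem (\cite{Ga}) states that an analytic mapping is regular at a point when
this dimension does not exceed its generic rank. So $\psi$ is regular at $a$. The fiber
$\psi^{-1}(b)$ is compact, hence near $b$ the set $X$ lies in a finite union of analytic
germs of dimension $k$. This proves (a). \qed

\subsection*{Proof of theorem \ref{thm4}.}

We use a family of mappings of Osgood's type, the kind from which Paw\l ucki built a set
that is not semicoherent (see \cite{BM3}). Choose increasing positive integers $N_j$
with $N_j/j\to\infty$ and $N_{m+1}>r_m$. The function
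\[\theta(t,v)=\sum_{j\ge1}t^{N_j}v^j\]
is holomorphic for $|t|<1$ and $v\in\C$. For $t\ne0$, $\theta(t,\cdot)$ is entire and is
not a polynomial, so it is not algebraic. On the box $|t|\le1/2$, $|x|\le1$, $|v|\le1$
put
\[\vp(t,x,v)=(t,\,x,\,xv,\,x\,\theta(t,v))=(t,y_1,y_2,y_3).\]
We parametrize the box by $\mathbf T^3$ by means of sines, and regard all functions on
the box as functions on the torus.

\emph{Finite classes.} For $m\ge1$ the polynomial
\[P_m(t;y)=y_1^{m-1}y_3-\sum_{j=1}^mt^{N_j}y_1^{m-j}y_2^j\]
is homogeneous of degree $m$ in $y$, and $P_m\circ\vp=t^{N_{m+1}}x^mw(t,v)$ with $w$
analytic. Let
\[f=|t|^{N_{m+1}-1/2}\,x^mw(t,v).\]
This function is of class $\cC^{r_m}$ and is $r_m$-flat on $\{t=0\}$. On each of the
sets $\{t>0\}$ and $\{t<0\}$ it equals $|t|^{-1/2}P_m\circ\vp$ up to sign. So
$f\in\cC^{r_m}_\vp$.

Suppose that $f=F\circ\vp$ with $F$ of class $\cC^m$. Let $F_m(t;y)$ be the homogeneous
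part of degree $m$ of the Taylor polynomial of $F(t,\cdot)$ at $0$. For $0<t\le1/2$,
differentiating $m$ times in $x$ at $x=0$ shows that $F_m-t^{-1/2}P_m$ vanishes at all
the points $y=(1,v,\theta(t,v))$, $|v|\le1$. As $\theta(t,\cdot)$ is not algebraic,
$F_m=t^{-1/2}P_m$. The coefficient of $y_1^{m-1}y_3$ in $F_m$ is then $t^{-1/2}$. It is
unbounded as $t\to0$, a contradiction.

\emph{Class $\cC^\infty$.} By \cite[Definition 1.2 and Theorem 1.13]{BM3}, it is enough
to check that the image $X$ is semicoherent. This means that it has a subanalytic
stratification such that, along each stratum, the ideal of formal series vanishing on
$X$ is generated by finitely many series whose coefficients are analytic and
subanalytic functions of the point.

Where $y_1\ne0$, the set $X$ is the closure of an open subset of the smooth
hypersurface $y_3=y_1\theta(t,y_2/y_1)$. The ideal is generated by the Taylor series of
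this equation. Its coefficients are subanalytic because $|y_2/y_1|\le1$ on $X$.

At a point $(t_0,0)$ with $t_0\ne0$ the ideal is zero. Indeed, take a nonzero formal
relation at $(t_0,0,0)$, divide it by the largest possible power of $t-t_0$, and set
$t=t_0$. A nonzero homogeneous part of the result would be an algebraic relation
between $v$ and $\theta(t_0,v)$.

Only the origin remains, and on a stratum reduced to a point there is nothing to check.
Any subanalytic stratification compatible with these three sets shows that $X$ is
semicoherent. \qed

\end{document}
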